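\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\Z}{\mathbf Z}
\newcommand{\un}{\mathbf 1}
\newcommand{\DD}{\mathbf D}
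\newcommand{\TT}{\mathbb T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\wed}{{\textstyle\bigwedge}}

\title[Motivic cohomology of shtukas]{Motivic Cohomology of Shtukas:\\ The Conjectures of Tate, Beilinson and Parshin for Regular Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the motivic cohomology of moduli stacks of $\GL_n$-shtukas with any number of moving legs, localized at an unramified cusp form satisfying an explicit regularity condition. The answer is the one predicted by the conjectures of Tate, Beilinson and Parshin. Over a non-hyperelliptic curve, the condition holds for a density one set of twists of any geometrically irreducible parameter. The main ingredient is a motivic Godement--Jacquet functional equation, which shows that an integrated Hecke kernel is finite-dimensional in the sense of Kimura.
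\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}
Fix a finite field $k=\mathbf F_q$, a smooth projective geometrically connected curve $X/k$ of genus $g\ge2$, and an integer $n\ge2$. For $\mu\in\{\pm1\}^r$, let $\Sht_n^\mu$ be the stack of rank $n$ shtukas with $r$ simple modifications of types $\mu_i$, modulo twisting by a fixed line bundle $\fL$ of degree one. The legs range over all of $X^r$, so $\Sht_n^\mu$ is smooth of dimension $nr$ over $k$.

The general linear higher theta series of Feng--Yun--Zhang \cite{FYZ2} take values in the Chow groups of such stacks. Their modularity theorem \cite{FYZ4} is a family of linear relations in those groups. One would like to know \emph{all} the relations, and indeed the groups themselves. For smooth projective varieties over $k$ there is a conjectural answer: Chow groups inject into cohomology (Beilinson), they span the Frobenius invariants (Tate), and higher Chow groups vanish rationally (Parshin); see \cite{Gei}. We prove these three statements for the part of $\Sht_n^\mu$ cut out by a sufficiently general cusp form.

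All coefficients are in $\Ql\cong\mathbf C$, with $\ell\nmid q$. Let $\pi$ be an everywhere unramified cuspidal automorphic representation of $\GL_n$ over $k(X)$, with central character trivial on $\fL$. Let $\sigma$ be the associated local system \cite{LL}, normalized as in \S\ref{ssec:hecke} so that it has weight $n-1$. Then
\begin{equation}\label{eq:L}
L(\sigma,t)=\prod_{i=1}^N(1-\alpha_it),\qquad N=n(2g-2),\qquad |\alpha_i|=q^{n/2}.
\end{equation}
For $\lambda\in\Z^N$ put $\alpha^\lambda=\prod\alpha_i^{\lambda_i}$. Call $\lambda$ \emph{constant} if its entries are all equal.

\begin{defn}\label{def:regular}
The representation $\pi$ is \emph{$r$-regular} if:
\begin{itemize}
\item[(R1)] $\alpha^\lambda\notin q^{\Z}$ for every non-constant $\lambda$ with $\sum|\lambda_i|\le r$;
\item[(R2)] there is no $c\in\Ql$ such that $c^{\deg x}$ is an eigenvalue of $\Fr_x$ on $\sigma$ for every closed point $x$.
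\end{itemize}
\end{defn}

A subscript $\pi$ denotes localization at the maximal ideal of the Hecke algebra defined by $\pi$.

\begin{thm}\label{thm:main}
Let $r\ge2$, let $\mu\in\{\pm1\}^r$, and let $\pi$ be $r$-regular. The following statements hold both with and without compact supports.
\begin{enumerate}
\item We have $H^i_{\mathrm{mot}}(\Sht_n^\mu,\Ql(j))_\pi=0$ unless $i=2j=nr$.
\item For every $j$, the cycle class map is an isomorphism
\[
\CH^j(\Sht_n^\mu)_\pi\xrightarrow{\ \sim\ }H^{2j}(\Sht^\mu_{n,\bar k},\Ql(j))_\pi^{\Fr=1}.
\]
The right side is the whole generalized eigenspace of $\Fr$ for the eigenvalue $1$.
\item If $\sum\mu_i=0$ and $r=2d$, then
\[
\dim\CH^{nd}(\Sht_n^\mu)_\pi=\sum_{d_1+\dots+d_N=d}\Bigl(\frac{d!}{d_1!\cdots d_N!}\Bigr)^2 .
\]
\end{enumerate}
\end{thm}

For $\mu=(1,-1)$ the dimension is $N$, and the proof gives a basis of horocycle classes lying over the graphs of $\Fr^0,\dots,\Fr^{N-1}$ in $X^2$. When $\sum\mu_i$ is a nonzero multiple of $N$, the determinant of $H^1(X_{\bar k},\sigma)$ can contribute Tate classes, and (2) shows that these are algebraic as well.

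Regularity is the typical behavior. Let $k_m/k$ be the extension of degree $m$ and let $J$ be the Jacobian of $X$. View a character $\chi$ of $J(k_m)$ as an unramified Hecke character trivial on $\fL$. If $\sigma$ is geometrically irreducible, then $\sigma|_{X_{k_m}}\otimes\chi$ corresponds to a cuspidal representation $\pi_\chi$.

\begin{thm}\label{thm:density}
Suppose that $X$ is not hyperelliptic and $\sigma$ is geometrically irreducible. Fix $r\ge2$, and let $\rho_m$ be the proportion of characters $\chi$ of $J(k_m)$ for which $\pi_\chi$ is $r$-regular. Then $\frac1M\sum_{m\le M}\rho_m\to1$. In particular, the conclusions of Theorem \ref{thm:main} hold for a density one set of the $\pi_\chi$.
\end{thm}

We stop short of the full conjectures for these stacks. We do not treat level structures, Hermitian shtukas, the Eisenstein spectrum, or the Tate classes that arise when (R1) fails. A self-dual $\pi$ may be $2$-regular but is never $4$-regular.

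\subsection{Prior work}
Three bodies of work bear on Theorem \ref{thm:main}.
\begin{enumerate}
\item \emph{Cohomology of shtukas.} The cuspidal $\ell$-adic cohomology is described by the work of Drinfeld, L.~Lafforgue \cite{LL}, V.~Lafforgue \cite{VL} and Lafforgue--Zhu \cite{LZ}. Special cycles in it were studied by Yun--Zhang \cite{YZ} and Wang \cite{Wang}.
\item \emph{Relations in Chow groups.} Modularity of higher theta series was proved on the generic fiber by Feng--Khan \cite{FK} and on the total space in \cite{FYZ4}. These results concern special cycles, and give no upper bound for the ambient group.
\item \emph{Cycles over finite fields.} Soul\'e \cite{Sou} used Frobenius eigenvalues to kill motivic cohomology. Kahn \cite{Kahn} and Jannsen \cite{Jan} combined this with Kimura--O'Sullivan finite-dimensionality \cite{Kim}. This gives the conjectures of Beilinson and Parshin for motives of abelian type that satisfy Tate's conjecture. As far as we know, the motives considered here have not been shown to be of abelian type.
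\end{enumerate}

\subsection{Applications}
By Theorem \ref{thm:main}(2), any linear relation among the cohomology classes of algebraic cycles on $\Sht_n^\mu$ holds in the $\pi$-part of the Chow group. The cycles need not be special. In particular, on that part, modularity of a generating series in cohomology implies its modularity in the Chow group. One can even test relations by intersection numbers.

\begin{cor}\label{cor:num}
Let $\sum\mu_i=0$, let $r=2d\ge2$, and let $\pi$ be $r$-regular. If a compactly supported class $z\in\CH_c^{nd}(\Sht_n^\mu)$ pairs to zero with all of $\CH^{nd}(\Sht_n^\mu)$, then $z$ vanishes in $\CH_c^{nd}(\Sht_n^\mu)_\pi$.
\end{cor}

\subsection{On the proof}
The motive of $\Sht_n^\mu$ is the Frobenius trace of a convolution of copies of one kernel $\sH$ and its dual. This kernel is the basic Hecke correspondence integrated over $X$, and it plays the role of $H^1(X_{\bar k},\sigma)$.

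\subsubsection{Finite-dimensionality of a kernel}
We do not prove that the motive of $\Sht_n^\mu$ is finite-dimensional. We prove finite-dimensionality for the \emph{convolution} product, which is enough. Exterior powers of $\sH$ are Laumon's averaging kernels \cite{Lau}. Their vanishing with coefficients in an irreducible local system of larger rank is the theorem of Deligne and of \cite{FGV,Gai}. The proofs of that theorem are $\ell$-adic.

For constant coefficients these kernels are built from open subsets of the linear spaces $\Hom(\cE,\cE')$. So we can imitate the Poisson summation of Godement--Jacquet \cite{GJ} using the motivic derived Fourier transform. This step is modeled on the proof of supermodularity in \cite{FYZ4}. Maps of lower rank would contribute error terms. We remove them by imposing a $!$-condition at one point $v$ and a $*$-condition at another point $w$. The resulting kernel $\sH'$ has an invertible top exterior power on all of $\Bun_n$ (Theorem \ref{thm:GJ}).

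\subsubsection{Eigenlines}
Partial Frobenius is an automorphism of $\sH'$ in the sense of \cite{VL,LZ}, and a trace formula identifies its characteristic polynomial with an $L$-function. After localizing at $\pi$, each simple zero splits off an \emph{invertible} summand. A tensor product of these lines either has a Frobenius eigenvalue that kills its motivic cohomology, or reduces to a stack of shtukas with no legs.

\section{Notation}

\subsection{Motives}\label{ssec:motives}
For an Artin stack $Y$ locally of finite type over $k$, let $\DM(Y)$ be the category of \'etale motives with $\Ql$-coefficients, with its six operations \cite[Appendix A]{Khan}, \cite[\S3]{FK}. We write $\un$ for the unit, $\DD$ for Verdier duality, and $\tw a$ for $(a)[2a]$. We use three standard facts; see \cite{Cis,FK}.
\begin{itemize}
\item[(M1)] There is a canonical isomorphism $\Fr^*K\cong K$, compatible with $\otimes$, $f^*$ and $f_!$. Over $k$ it gives a natural automorphism $\Fr$ of every motive. It acts on $\un(-1)$ by $q$ and realizes to geometric Frobenius.
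\item[(M2)] The group $H^i_{\mathrm{mot}}(k_m,\Ql(j))$ is $\Ql$ for $i=j=0$ and vanishes otherwise (Quillen).
\item[(M3)] If $f\colon Z\to Y$ and $f'\colon Z'\to Y$ are proper and representable, and $Z,Z'$ are smooth, then
\[
\Hom(f_*\un,f'_*\un\tw a)=\CH_{\dim Z'-a}(Z\times_YZ').
\]
\end{itemize}
Put $M_\mu=R\Gamma_c(\Sht_n^\mu,\un)\in\DM(k)$. Motivic cohomology with and without compact supports is given, respectively, by
\[
\Hom(\un,M_\mu(j)[i])\qquad\text{and}\qquad\Hom(M_\mu\tw{nr},\un(j)[i]).
\]
Chow groups are the case $i=2j$. Endomorphisms of $M_\mu$ act on the second group by precomposition.

\subsection{Kernels}\label{ssec:kernels}
Put $\Bun=\Bun_n/\fL^{\Z}$. A \emph{kernel} is an object of the homotopy category of $\DM(\Bun\times\Bun)$. Kernels form a monoidal category under $!$-convolution $*$. The \emph{trace} of a kernel $K$ is
\[
\sS(K)=R\Gamma_c\bigl(\Bun,(\mathrm{id},\Fr)^*K\bigr)\in\DM(k).
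\]

A kernel is a \emph{translation of type $(j)[i]$} if it is the $!$-pushforward, along the graph of $\cE\mapsto\cE\otimes\mathfrak M$ for some line bundle $\mathfrak M$ on $X$, of a motive that is locally $\un(j)[i]$. Translations are invertible, and types add under convolution. The stack of isomorphisms $\cE\otimes\mathfrak M\cong\Fr^*\cE$ in $\Bun$ is \'etale over $k$. Hence the trace of a translation of type $(j)[i]$ is a direct sum of Artin motives, twisted by $(j)[i]$.

\part{Finite-dimensionality of Hecke kernels}

\section{The tensor category of Hecke kernels}

\subsection{Fusion}
Let $V$ be the standard representation of $\GL_n$. For a finite set $I$, let $\Hk_I$ classify points $(x_i)_{i\in I}$ of $X$, two bundles, and an isomorphism between them away from the $x_i$. The $\ell$-adic Satake equivalence attaches to each representation $W$ of $\GL_n^I$ a complex on $\Hk_I$ \cite[Th\'eor\`eme 1.17]{VL}. The assignment is functorial in $W$ and takes $\boxtimes$ to convolution. For a map $I\to I'$, it takes restriction of representations to pullback along $X^{I'}\to X^I$.

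We normalize it so that $V$ gives the constant sheaf on the stack of simple upper modifications. Then $V^\vee$ gives $\un\tw{n-1}$ on the stack of simple lower modifications. All the complexes lie in even degrees, and permutations of the legs act geometrically, without signs.

The following lifting argument is well known; compare \cite{Zhu,RS,CHS}.

\begin{lemma}\label{lem:satake}
These complexes lift to motives on $\Hk_I$. The functoriality, convolution and fusion isomorphisms lift too, and satisfy the same identities.
\end{lemma}

\begin{proof}
Let $f\colon Z\to\Hk_I$ classify chains of simple modifications of prescribed types, each at a prescribed leg. If $b$ of them are lower, attach to $Z$ the motive $f_*\un\tw{(n-1)b}$. The stack $Z$ is smooth and $f$ is proper.

Given two such stacks, $Z\times_{\Hk_I}Z'$ has dimension at most $e=(\dim Z+\dim Z')/2$, by semismallness of convolution. If it is nonempty, the two chains have the same total degree, so $\dim Z'-(n-1)(b'-b)=e$. By (M3), the morphisms between the two motives have a basis indexed by the $e$-dimensional components. The same holds for their realizations.

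Thus realization is fully faithful on the category of summands of sums of these motives. That category is stable under convolution and fusion. Its image contains every Satake complex, since every irreducible representation of $\GL_n$ occurs in some $V^{\otimes a}\otimes V^{\vee\otimes b}$.
\end{proof}

Let $\sK_W$ denote the $!$-pushforward of this motive to $X^I\times\Bun\times\Bun$.

\subsection{Integrating the legs}
For a representation $W$ of $\GL_n$ and a constructible $\cA\in\DM(X)$, let $\sH(W,\cA)$ be the pushforward of $\sK_W\otimes\cA$ along $X$. This kernel is exact in $\cA$. The convolution $\sH(W,\cA)*\sH(W',\cA')$ is the pushforward of $\sK_{W\boxtimes W'}\otimes(\cA\boxtimes\cA')$ along $X^2$. So exchanging the two legs gives a symmetry.

Let $\Delta\colon X\to X^2$ be the diagonal. By the K\"unneth formula \cite{JY}, the identity of $\cA$ and the evaluation pairing give maps
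\begin{equation}\label{eq:cupcap}
\Delta_*\un\to\cA\boxtimes\DD\cA,\qquad \cA\boxtimes\DD\cA\to\Delta_*\DD\un .
\end{equation}
Tensor these with $\sK_{W\boxtimes W^\vee}$, which restricts on $\Delta$ to $\sK_{W\otimes W^\vee}$. Compose with the coevaluation and evaluation of $W$, and integrate over the proper curve $X$. We obtain a \emph{cup} and a \emph{cap}
\[
\un\to\sH(W,\cA)*\sH(W^\vee,\DD\cA),\qquad \sH(W,\cA)*\sH(W^\vee,\DD\cA)\to\un .
\]

Let $\cP$ be the category whose objects are formal convolutions of the $\sH(W,\cA)$. Its morphisms are the morphisms of kernels generated, under linear combination, composition and convolution, by functoriality in $(W,\cA)$, symmetries, cups and caps. We adjoin finite sums and summands.

\begin{lemma}
The category $\cP$ is rigid symmetric monoidal, with $\sH(W,\cA)^\vee=\sH(W^\vee,\DD\cA)$.
\end{lemma}

\begin{proof}
The axioms for the symmetry, and its naturality for the generating morphisms, follow from the compatibility of fusion with composition of maps of finite sets. A zigzag composite on $X^3$ is computed on the small diagonal. There it is the tensor product of the zigzag for $W$ and the zigzag for \eqref{eq:cupcap}, and both are identities.
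\end{proof}

Exterior powers of kernels are always taken in $\cP$.

\subsection{The basic kernels}\label{ssec:basic}
For a closed point $x$, let $i_x$ be its inclusion and $j_x$ the inclusion of its complement. Fix distinct closed points $v,w$ and put $\cA'=j_{v!}\un\otimes j_{w*}\un$. Define
\[
\sT_x=\sH(V,i_{x*}\un),\qquad \sH=\sH(V,\un[1]),\qquad \sH^!=\sH(V,j_{v!}\un[1]),\qquad \sH'=\sH(V,\cA'[1]).
\]
Localization and purity on $X$ give exact triangles of kernels, all of whose maps lie in $\cP$:
\begin{equation}\label{eq:triangles}
\sT_v\to\sH^!\to\sH,\qquad\qquad \sH^!\to\sH'\to\sT_w(-1).
\end{equation}

Over $\bar k$, the kernel $\sT_x$ is the sum of the kernels $\sH(V,i_{y*}\un)$ for $y$ above $x$. Each functor $W\mapsto\sH(W,i_{y*}\un)$ is symmetric monoidal. Hence $\wed^{n\deg x+1}\sT_x=0$, and
\begin{equation}\label{eq:detT}
\det\sT_x:=\wed^{n\deg x}\sT_x\ \text{ is a translation of type }\tw{-a\deg x},\qquad a:=\tfrac{n(n-1)}2 .
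\end{equation}

Let $\sH^\mu$ be the convolution whose $i$th factor is $\sH$ if $\mu_i=1$ and $\sH^\vee$ if $\mu_i=-1$. Let $r_\pm$ be the number of entries of $\mu$ equal to $\pm1$. By base change,
\begin{equation}\label{eq:motive}
\sS(\sH^\mu)=M_\mu\tw{nr_-}[r_+-r_-].
\end{equation}

\section{The motivic functional equation}

\subsection{Setup and statement}
Put $\delta=\deg v+\deg w$ and $N'=N+n\delta$.

\begin{thm}\label{thm:GJ}
We have $\wed^d\sH'=0$ for $d>N'$. The kernel $\wed^{N'}\sH'$ is a translation of type
\[
\tw{-nN/2-a\delta}(-n\deg w)[N].
\]
\end{thm}

Let $\FT$ be the unshifted motivic Fourier transform on derived vector bundles, defined by the Artin--Schreier motive $\mathrm{AS}$. We use the following properties, stated in \cite[\S5.3]{FYZ4} and proved by Zhou \cite{Zhou}. The transform commutes with base change. On a bundle of rank $e$ one has $\DD\circ\FT\cong\FT\circ\DD\circ[-1]^*\tw e$. For a linear map $\rho$ of virtual relative dimension $e$, with dual map $\widehat\rho$, one has
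\begin{equation}\label{eq:FTfunct}
\FT\circ\rho^*\cong\widehat\rho_!\circ\FT\tw{-e}.
\end{equation}

\subsection{Local Fourier transforms}
Identify $\Mat_n$ with its dual by the trace form, and let $j\colon\GL_n\to\Mat_n$ be the inclusion.

\begin{lemma}\label{lem:local}
On $\GL_n$ we have $\FT(j_!\un)\cong\un(-a)[-n^2]$ and $\FT(j_*\un)\cong\un(-a-n)[-n^2]$. Moreover, $\FT(j_*\un)$ vanishes outside $\GL_n$.
\end{lemma}

\begin{proof}
By homogeneity, the first restriction is constant with value $R\Gamma_c(\GL_n,\tr^*\mathrm{AS})$. Let $U\subset B$ be the upper unitriangular and upper triangular matrices. The function $u\mapsto\tr(uh)$ on $U$ is affine linear, and it is constant exactly when $h\in B$. Integrating first along the cosets $Uh$, we may therefore replace $\GL_n$ by $B$. Since $R\Gamma_c(\mathbf G_m,\mathrm{AS})=\un[-1]$, the value is $\un\tw{-a}[-n]=\un(-a)[-n^2]$. The second formula follows by Verdier duality.

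Let $\xi$ be a singular matrix. By equivariance we may assume that $h\mapsto\tr(\xi h)$ factors through the map $p$ that forgets the last column. It then suffices to show that $p_!j_*\un=0$, or dually that $p_*j_!\un=0$. Scaling the last column contracts both $\Mat_n$ and $Z=\{\det=0\}$ fiberwise onto the zero section of $p$. By homotopy invariance, $p_*\un\to p_*\un_Z$ is an isomorphism. Its fiber is $p_*j_!\un$.
\end{proof}

\subsection{Exterior powers}
Let $B_d$ be the stack of pairs $(\cE,\cE')$ of rank $n$ bundles with $\deg\cE'-\deg\cE=d$, modulo simultaneous twisting by $\fL$. On $B_d$ consider the linear map of derived vector bundles
\[
\rho\colon\cV=\RHom(\cE,\cE')\longrightarrow\cV_v\times\cV_w,\qquad \cV_x=\Hom(\cE|_x,\cE'|_x).
\]
Let $\cG=j_!\un\boxtimes j_*\un$ on the target, where $j$ denotes the inclusion of the isomorphisms in each factor. Let $\varpi\colon\cV\to B_d$ be the projection.

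\begin{lemma}\label{lem:springer}
The kernel $(\wed^d\sH')[-d]$ is the $!$-pushforward of $\varpi_!\rho^*\cG$ to $\Bun\times\Bun$.
\end{lemma}

\begin{proof}
By the Koszul sign rule, this kernel is the $S_d$-invariant part of $\sH(V,\cA')^{*d}$. Let $\Mod_d\subset\cV$ be the smooth open substack of injective maps $\varphi$. Let $p\colon\widetilde{\Mod}_d\to\Mod_d$ classify complete flags between $\cE$ and $\cE'$. This map is proper, small, and generically an $S_d$-torsor \cite{Lau}. By (M3), an endomorphism of $p_*\un$ is determined by its generic restriction. Hence the symmetrizer is $1/d!$ times the composite $p_*\un\to\un\to p_*\un$ of the trace and the unit. It follows that $(p_*\un)^{S_d}=\un$.

Let $J_x$ be the inclusion of the open substack of $\Mod_d$ on which $\varphi$ is invertible at $x$. The leg map $\widetilde{\Mod}_d\to X^d$ is smooth. By smooth base change, the K\"unneth formula and the projection formula, the pullback of $\cA'^{\boxtimes d}$ has direct image
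\[
J_{v!}\un\otimes J_{w*}J_w^*p_*\un
\]
on $\Mod_d$. The invariant part is $J_{v!}\un\otimes J_{w*}\un$.

Next, the map from $\Mod_d$ to the stack of triples $(\cE|_w,\cE'|_w,\varphi|_w)$ is smooth. Indeed, the obstruction to lifting $\varphi$ lies in $H^1(\mathcal Hom(\cE,\cE')(-w))$. The space $H^1(\mathcal End(\cE')(-w))$ surjects onto it, because $\varphi$ is generically invertible. So the obstruction can be removed by changing the lift of $\cE'$. The map from $\cV_w$ to the same stack is also smooth. Therefore $J_{w*}\un$ is the pullback of $j_*\un$, and the invariant part is $\rho^*\cG|_{\Mod_d}$.

Finally, $\rho^*\cG$ vanishes off $\Mod_d$, since a map that is invertible at $v$ is injective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:GJ}}
The fiber of $\rho$ is $\RHom(\cE,\cE'(-v-w))$, which has virtual rank
\[
e=nd+n^2(1-g)-n^2\delta.
\]
By Serre duality, the fiber of $\widehat\rho$ over the zero section is
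\[
\cV'=\RHom(\cE',\cE\otimes\omega_X(v+w)).
\]
Its map $\rho'$ to the dual of $\cV_v\times\cV_w$ takes residues at $v$ and $w$. Write $\varpi'\colon\cV'\to B_d$ for the projection. Restricting \eqref{eq:FTfunct} to the zero section gives
\begin{equation}\label{eq:poisson}
\varpi_!\rho^*\cG\cong\varpi'_!\rho'^*\FT(\cG)\tw{-e}.
\end{equation}

Apply Lemma \ref{lem:local} at each geometric point above $v$ and $w$. It shows that $\rho'^*\FT(\cG)$ vanishes at $\psi\colon\cE'\to\cE\otimes\omega_X(v+w)$ unless $\psi$ is invertible at $w$. Such a $\psi$ is injective, with cokernel of length $N'-d$. If $d>N'$ there is no such $\psi$, so \eqref{eq:poisson} vanishes.

If $d=N'$, these $\psi$ are exactly the isomorphisms, and they form the graph of tensoring by $\omega_X(v+w)$. On this graph $\rho'^*\FT(\cG)$ is locally $\un(-a\delta-n\deg w)[-n^2\delta]$, and $e=nN/2$. Since $N'-n^2\delta=N-2a\delta$, Lemma \ref{lem:springer} gives the stated type. \qed

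\part{Motivic cohomology of shtukas}

\section{Partial Frobenius and its eigenlines}

\subsection{Adjoining partial Frobenius}
Pullback along $(\cE,\cE')\mapsto(\cE',\Fr^*\cE)$, together with (M1), gives an isomorphism $\sS(B*A)\cong\sS(A*B)$. For $A,B\in\cP$, compose it with the symmetry to obtain an automorphism $\Phi_A$ of $\sS(A*B)$. This is the partial Frobenius on the legs of $A$, as in \cite[\S3]{VL}. By construction it has the following properties.
\begin{itemize}
\item It is natural in $A$ and $B$ for morphisms of $\cP$.
\item We have $\Phi_{\un}=\mathrm{id}$ and $\Phi_{A*A'}=\Phi_A\Phi_{A'}=\Phi_{A'}\Phi_A$.
\item For $B=\un$, it is the automorphism $\Fr$ of $\sS(A)$.
\end{itemize}

Let $\cQ$ be the category with the same objects as $\cP$, whose morphisms $A\to A'$ are the natural transformations $\sS(A*-)\to\sS(A'*-)$ generated by $\cP$ and by the $\Phi^{\pm1}$ on the various factors. The properties above make $\cQ$ a rigid symmetric monoidal category. In it, $\Phi$ is a tensor automorphism of the identity functor. The ring $\End_\cQ(\un)$ is commutative and acts on every $\sS(B)$. For $A\in\cQ$ put
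\[
P_A(t)=\sum_{i\ge0}(-t)^i\tr(\Phi\mid\wed^iA)=\exp\Bigl(-\sum_{m\ge1}\tr(\Phi^m\mid A)\frac{t^m}m\Bigr)\in\End_\cQ(\un)[[t]].
\]

\begin{lemma}[Trace formula]\label{lem:trace}
For constructible $\cA\in\DM(X)$ and $m\ge1$, we have in $\End_\cQ(\un)$
\[
\tr\bigl(\Phi^m\mid\sH(V,\cA)\bigr)=\sum_{\deg x\mid m}\tr\bigl(\Fr_x^{m/\deg x}\mid\cA_x\bigr)\,\tr(\Phi^m\mid\sT_x),
\]
where $\cA_x$ is the stalk of the $\ell$-adic realization.
\end{lemma}

\begin{proof}
Fix $B\in\cP$. Let $\mathcal H\in\DM(X^2)$ be the trace of $\sK_{V\boxtimes V^\vee}*B$, taken relative to $X^2$. The operator $\Phi$ on the first factor is induced by an isomorphism $(\Fr\times\mathrm{id})^*\mathcal H\cong\mathcal H$ and by $\Fr^*\cA\cong\cA$. Let $\Gamma$ be the translate of $\Delta$ under $\Fr^m\times\mathrm{id}$. From \eqref{eq:cupcap} we get
\[
u_\cA\colon\Delta_*\un\to\cA\boxtimes\DD\cA\to\Gamma_*\DD\un .
\]
The left side of the formula acts on $\sS(B)$ as $R\Gamma(X^2,\mathcal H\otimes u_\cA)$, composed on each side with a map that does not involve $\cA$. So it depends linearly on $u_\cA$.

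By base change, $\Hom(\Delta_*\un,\Gamma_*\DD\un)=\CH_0(\Delta\cap\Gamma)$. This is the space of functions on the closed points of degree dividing $m$, and realization is injective on it. The values of $u_\cA$ are the Lefschetz--Verdier local terms of Frobenius, which equal the traces on stalks \cite{Var}. For $\cA=i_{x*}\un$ we get the characteristic function of $x$, or zero if $\deg x\nmid m$. The formula follows.
\end{proof}

\subsection{Hecke operators}\label{ssec:hecke}
By \S\ref{ssec:basic} and Lemma \ref{lem:trace}, we can write
\[
P_{\sT_x}(t)=\sum_{i=0}^n(-1)^iT_{x,i}\,t^{i\deg x}.
\]
The element $T_{x,i}$ is V.~Lafforgue's creation--Frobenius--annihilation operator for $\wed^iV$ at $x$. By \cite[Proposition 6.2]{VL}, it extends the usual Hecke operator across the locus where a leg meets $x$. This is the Hecke action meant in the Introduction. Let $\TT\subset\End_\cQ(\un)$ be the subalgebra generated by all the $T_{x,i}$.

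The algebra $\TT$ acts in the usual way on $\Hom(\un,\sS(\un))=C_c(\Bun(k))$. Let $f$ be the spherical vector of $\pi$ in this space, and let $\fm\subset\TT$ be its annihilator. We normalize $\sigma$ by
\[
P_{\sT_x}(t)\equiv E_x(t):=\det(1-t^{\deg x}\Fr_x\mid\sigma)\pmod\fm .
\]
By \cite{LL}, $\sigma$ exists, is irreducible, and is pure of weight $n-1$. Then \eqref{eq:L} follows from \cite{Del}.

In Lemma \ref{lem:trace}, the stalk traces of $\cA'$ are $0$ at $v$, $1-q^m$ at $w$, and $1$ elsewhere. Hence $P_{\sH'}(t)$ has coefficients in $\TT$, and
\begin{equation}\label{eq:charpoly}
P_{\sH'}(t)\equiv E_v(t)\,L(\sigma,t)\,E_w(qt)\pmod\fm .
\end{equation}
The right side has degree $N'$. The inverse roots of its three factors have weights $n-1$, $n$ and $n+1$, respectively.

\subsection{Splitting off eigenlines}
Let $\cO$ be the henselization of $\TT_\fm$. It is faithfully flat over $\TT_\fm$. Let $\cQ_\cO$ be the idempotent completion of $\cQ\otimes_\TT\cO$.

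Suppose that $\Phi_A$ is killed by a monic polynomial over $\cO$. By Hensel's lemma, $A=\bigoplus_\beta A_\beta$ in $\cQ_\cO$, where $\Phi$ is killed on $A_\beta$ by a monic polynomial reducing to a power of $z-\beta$. This decomposition is independent of the polynomial and is respected by morphisms. The next lemma is a variant of Kimura's arguments \cite{Kim}.

\begin{lemma}\label{lem:lines}
Suppose that $\wed^{D+1}A=0$, and that $P_A(t)\in\cO[t]$ reduces to a polynomial $\prod_\beta(1-\beta t)^{m_\beta}$ of degree $D$. Then:
\begin{enumerate}
\item The polynomial $\chi_A(z)=z^DP_A(1/z)$ kills $\Phi_A$.
\item We have $\dim A_\beta=m_\beta$ and $\wed^{m_\beta+1}A_\beta=0$.
\item If $m_\beta=1$, then $A_\beta$ is invertible, and $\Phi$ acts on it by an element of $\cO$ lifting $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Compose $\mathrm{id}*\Phi^{*D}$ with the antisymmetrizer of $A^{*(D+1)}$, which is zero. Taking the trace over the last $D$ factors gives the Cayley--Hamilton identity.

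(2) The element $z$ is a unit in the free $\cO$-algebra $\cO[z]/(\chi_A)$. So the idempotent belonging to $\beta$ is represented by a polynomial with no constant term. By Newton's identities, $\tr(\Phi^m\mid A)$ equals the trace of $z^m$ on this algebra for all $m\ge1$. Hence the idempotent has trace $m_\beta$ on $A$.

The trace over one factor of the antisymmetrizer of $A_\beta^{*(i+1)}$ is $(m_\beta-i)/(i+1)$ times the antisymmetrizer of $A_\beta^{*i}$. So for $i>m_\beta$, vanishing of $\wed^{i+1}A_\beta$ implies vanishing of $\wed^iA_\beta$. Now descend from $i=D$.

(3) By (2), the symmetry of $A_\beta*A_\beta$ is the identity. Dualizing one factor shows that $\mathrm{cup}\circ\mathrm{cap}$ is the identity of $A_\beta*A_\beta^\vee$. Also $\mathrm{cap}\circ\mathrm{cup}=\dim A_\beta=1$. Finally, the factor of $\chi_A$ belonging to $\beta$ is linear.
\end{proof}

The lemma applies to $\sT_v$ and $\sT_w(-1)$. By Theorem \ref{thm:GJ} and \eqref{eq:charpoly}, it also applies to $\sH'$.

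\section{Proof of the main theorem}

Throughout this section $\pi$ is $r$-regular, with $r\ge2$. By (R1) the $\alpha_i$ are distinct. So $\mathsf L_i:=\sH'_{\alpha_i}$ is invertible by Lemma \ref{lem:lines}.

\subsection{Removing the auxiliary points}
We use four functors on $\cQ_\cO$. Each sends $A$ to $h(\sS(A))\otimes_\TT\cO$, where $h(M)$ is one of
\[
\bigoplus_{i,j}\Hom(\un,M(j)[i]),\qquad \bigoplus_{i,j}\Hom(M,\un(j)[i]),
\]
or one of their $\ell$-adic analogues over $\bar k$. The cycle class maps are natural transformations between these functors.

Call a morphism $u$ of $\cQ_\cO$ an \emph{equivalence} if all four functors take $u*\mathrm{id}_B$ to an isomorphism, for every $B$. Write $A\sim A'$ if $A$ and $A'$ are joined by a chain of equivalences. Equivalences are stable under convolution, and hence under exterior powers. They commute with $\Phi$.

Let $\sH'_-$ and $\sH'_+$ be the sums of the $\sH'_\beta$ over the $\beta$ of weight $n-1$ and of weight $n+1$, respectively.

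\begin{prop}\label{prop:compare}
We have $\sH=\bigoplus_{i=1}^N\sH_{\alpha_i}$ in $\cQ_\cO$, and
\[
\sH_{\alpha_i}\sim\mathsf L_i,\qquad(\sH_{\alpha_i})^\vee\sim\mathsf L_i^{-1},\qquad\sH'_-\sim\sT_v,\qquad\sH'_+\sim\sT_w(-1).
\]
\end{prop}

\begin{proof}
Apply $\sS(-*B)$ to \eqref{eq:triangles}. This gives exact triangles on which $\Phi$ and $\TT$ act compatibly. Hence $\chi_{\sT_v}\chi_{\sH'}\chi_{\sT_w(-1)}$ kills $\Phi$ on $\sH^!$ and on $\sH$, and both objects decompose.

If $\sH_\beta\ne0$, then one of the following holds:
\begin{itemize}
\item $\beta$ is some $\alpha_i$;
\item $\beta^{\deg v}$ is an eigenvalue of $\Fr_v$;
\item $(\beta/q)^{\deg w}$ is an eigenvalue of $\Fr_w$.
\end{itemize}
The weight of $\beta$ determines which case occurs. But $\sH_\beta$ does not depend on $v$ and $w$, which were arbitrary distinct points. So the second case would hold for every $v$, and the third for every $w$. Both are excluded by (R2).

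Now take the long exact sequences attached to \eqref{eq:triangles}, tensor them with the flat algebra $\cO$, and decompose according to $\beta$. The kernels $\sT_v$, $\sH$ and $\sT_w(-1)$ contribute only in weights $n-1$, $n$ and $n+1$, respectively. This gives the first, third and fourth equivalences. The second follows in the same way from the dual triangles. These are exact because they come from applying $\sH(V^\vee,\DD(-))$ to exact triangles on $X$.
\end{proof}

For $\lambda\in\Z^N$, write $\mathsf L^\lambda=\mathsf L_1^{\lambda_1}*\cdots*\mathsf L_N^{\lambda_N}$.

\begin{cor}\label{cor:det}
If $\lambda=(e,\dots,e)$, then $\mathsf L^\lambda$ is equivalent to an object of $\cP$ that is a translation of type $\tw{-enN/2}[eN]$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:lines}(2) and Proposition \ref{prop:compare},
\[
\wed^{N'}\sH'\ \sim\ \mathsf L_1*\cdots*\mathsf L_N*\det\sT_v*\det(\sT_w(-1)).
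\]
The cap of an invertible kernel is an isomorphism of kernels, hence an equivalence. So we may move the last two factors to the left side and take $e$th powers, for $e$ of either sign. The type is read off from Theorem \ref{thm:GJ} and \eqref{eq:detT}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:main}}
By faithful flatness, we may prove (1) and (2) after tensoring with $\cO$. By Proposition \ref{prop:compare}, $\sH^\mu$ is a sum of $N^r$ objects indexed by sequences $(i_1,\dots,i_r)$. Each is equivalent to $\mathsf L^\lambda$, where
\[
\lambda_i=\sum_{s:\,i_s=i}\mu_s .
\]
In particular $\sum|\lambda_i|\le r$. By \eqref{eq:motive}, all the cohomology groups of $\Sht_n^\mu$ decompose accordingly. The decomposition is compatible with $\Fr$ and with cycle classes.

Suppose $\lambda$ is not constant. On $\mathsf L^\lambda$ the operator $\Phi$ is an element of $\cO$ lifting $\alpha^\lambda$. By (R1), $\Phi-q^j$ is invertible for every $j\in\Z$. So this summand contributes no generalized Frobenius invariants to any Tate twist of the $\ell$-adic cohomology. By (M1), $\Phi$ acts on each motivic cohomology group by an integral power of $q$. So the summand contributes no motivic cohomology either.

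Suppose $\lambda=(e,\dots,e)$, so that $r_+-r_-=eN$. By Corollary \ref{cor:det} and \eqref{eq:motive}, the contribution of this summand is that of a direct sum of Artin motives, twisted by
\[
\tw{-enN/2-nr_-}=\tw{-nr/2},
\]
and then tensored with $\cO$. By (M2), such a sum has motivic cohomology only for $i=2j=nr$. In that degree the cycle class map identifies it with the Frobenius invariants, and these equal the generalized invariants. All of this is preserved by flat base change. This proves (1) and (2).

For (3), the only constant $\lambda$ that occurs is $0$, and $\mathsf L^0=\un$. The number of sequences with $\lambda=0$ is the displayed sum. It remains to see that $C_c(\Bun(k))$ and its dual have one-dimensional localizations at $\fm$. By multiplicity one and the spectral decomposition \cite{MW}, the Hecke eigensystems in the orthogonal complement of $f$ lie in finitely many closed algebraic families. These consist of other cusp forms and of Eisenstein eigensystems. None of them contains $\fm$, by \cite{JS}. So some element of $\TT\smallsetminus\fm$ kills the complement of $f$, as required. \qed

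\begin{proof}[Proof of Corollary \ref{cor:num}]
Put $H=H_c^{2nd}(\Sht^\mu_{n,\bar k},\Ql(nd))$. The proof above gives $H_\pi=U\oplus(\Fr-1)H_\pi$, where $U=\CH_c^{nd}(\Sht_n^\mu)_\pi$ is finite-dimensional. Thus $U^\vee$ embeds in the Frobenius invariants of $H^\vee$, which is ordinary cohomology by Poincar\'e duality. By Theorem \ref{thm:main}(2), some $s\in\TT\smallsetminus\fm$ carries $U^\vee$ into the image of $\CH^{nd}(\Sht_n^\mu)$. Since $s$ is invertible on $U^\vee$, every element of $U^\vee$ is algebraic. Hence $z$ pairs to zero with $U^\vee$, and its image in $U$ vanishes.
\end{proof}

\section{Regularity of twists}

We prove Theorem \ref{thm:density} by treating the two conditions in turn.

\subsection{Condition (R1)}
We use the following theorem of Katz and Forey--Fres\'an--Kowalski \cite[Chapter 4 and \S11.1]{FFK}. Let $X$ be non-hyperelliptic, and let $\sigma$ be pure and geometrically irreducible. Then there is a compact group $K$ with $\mathrm{SU}(N)\subset K\subset\mathrm U(N)$ such that the unitarized Frobenius classes on $H^1(X_{\bar k},\sigma\otimes\chi)$ equidistribute in $K$. Here $\chi$ runs over the characters of $J(k_m)$, and one takes the Ces\`aro mean over $m$.

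If (R1) fails, then comparing absolute values shows that the unitarized eigenvalues satisfy $\gamma^\lambda=1$ for one of finitely many non-constant $\lambda$. Such a $\lambda$ is a nontrivial character of the maximal torus of $\mathrm{SU}(N)$. The resulting closed subset of $K$ therefore has measure zero in each coset of $\mathrm{SU}(N)$, and so in $K$. Hence (R1) fails on a set of density zero.

\subsection{Condition (R2)}
Suppose (R2) fails for $\pi_\chi$, with constant $c$. Then $c$ is an $\ell$-adic unit. By the Chebotarev theorem, $\chi(h)^{-1}$ is an eigenvalue of $\sigma(h)$ for every $h\in\pi_1(X_{\bar k})$.

Let $G$ be the geometric monodromy group of $\sigma$, and let $\Pi\subset\pi_1(X_{\bar k})$ be the preimage of its identity component $G^\circ$. Since $\chi$ has finite order, the Zariski closure of $(\sigma,\chi)(\Pi)$ is $G^\circ\times\chi(\Pi)$. Evaluating the eigenvalue condition at $1\in G^\circ$ gives $\chi(\Pi)=1$. So the geometric character attached to $\chi$ factors through $\pi_0(G)$.

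Distinct characters of $J(k_m)$ give distinct geometric characters, because the Lang cover of $X$ is geometrically connected. Thus (R2) fails for at most $|\pi_0(G)|$ characters for each $m$. This completes the proof of Theorem \ref{thm:density}. \qed

\end{document}
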